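\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\opn}[1]{\left\Vert #1\right\Vert_{\mathrm{op}}}
\newcommand{\trn}[1]{\left\Vert #1\right\Vert_{\mathrm{tr}}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\HH}{\mathbb{H}}
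\newcommand{\FF}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}

\title[Lipschitz functions of Haar unitary and GUE matrices]{Lipschitz functions of Haar unitary and GUE matrices are polynomials in operator norm, and application to strong convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U^N$ be a $d$-tuple of independent Haar unitary matrices of size $N$, and $f$ a matrix-valued map which commutes with unitary conjugation and has Lipschitz entries. The map need not be given by a formula, and it may change arbitrarily with $N$. We prove that, with probability at least $1-e^{-cN}$, the matrix $f(U^N)$ is $\varepsilon$-close in operator norm to one of finitely many fixed noncommutative polynomials in $U^N$. The same holds for GUE matrices. For all such models, convergence in distribution therefore implies strong convergence, also after tensoring with matrices of size $e^{o(N)}$, and the spectrum has neither outliers nor gaps. The main step is a Haagerup inequality which holds in every dimension: if $h$ is an equivariant polynomial map of degree $n$ in any number of GUE matrices $X^N$, then
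$$\E\big[\Vert h(X^N)\Vert^2\big]\ \leq\ C\,(n+1)^{9}\ \E\Big[\tfrac1N\Tr\big(h(X^N)^*h(X^N)\big)\Big]$$
for a universal constant $C$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Voiculescu \cite{Voi} showed that the normalized traces of polynomials in independent GUE or Haar unitary matrices are described, when the dimension grows, by free probability. Normalized traces cannot detect a single eigenvalue. It took a separate theorem, due to Haagerup and Thorbj\o rnsen \cite{HT} for the GUE and to Collins and Male \cite{CM} for the unitary group, to see that operator norms converge too. This property is called strong convergence. It has since been obtained by several methods, among them interpolation with free operators \cite{Par,BBH}, nonbacktracking operators \cite{BC} and the polynomial method \cite{CGH}. Its tensor version is the input of Hayes' approach to the Peterson--Thom conjecture \cite{Hay}.

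These proofs start from an expression which makes sense in every dimension. Parraud \cite{Par}, for instance, considers a polynomial $P$ and a smooth function $\phi$, and expands $\E[\tr\phi(P(U^N))]$ in powers of $N^{-2}$. If $\phi$ vanishes near the limiting spectrum then so do all the coefficients, and there is no room left for an outlier. Matrices which are only defined implicitly have been reached by first producing such an expression. Guionnet and Shlyakhtenko \cite{GS} do this for the Langevin dynamics of convex polynomial potentials. Jekel, Nikitopoulos and Parraud \cite{JNP} do it for transport maps, within a space of noncommutative smooth functions. In \cite{Jek,JLS}, being approximable by trace polynomials is assumed of the data and then propagated.

This leaves open a basic question: which functions of $U^N$ converge strongly, and why? We show that symmetry and continuity are enough, and that the expression always exists. We write $\norm{\cdot}$ for the operator norm, $|\cdot|$ for the non-normalized Hilbert--Schmidt norm of a tuple, and $\tr$ for the normalized trace. The domain of our maps is either $\U_N^d$ or $\HH_N^d$, the $d$-tuples of unitary or of Hermitian matrices.

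\begin{defi}
A map $f$ with values in $\M_N(\C)$ is \textbf{equivariant} if $f(VAV^*)=Vf(A)V^*$ for every tuple $A$ and every $V\in\U_N$. It is \textbf{$K$-Lipschitz} if for all $A,B$,
\begin{equation}\label{lip}
\norm{f(A)-f(B)}\leq K\,|A-B| .
\end{equation}
\end{defi}

\begin{theorem}\label{main}
Let us fix the following data:
\begin{itemize}
\item an integer $d\geq1$ and real numbers $K,\varepsilon>0$,
\item for each $N$, a $d$-tuple $W^N$ of independent Haar unitary matrices of size $N$ (or, for each $N$, a $d$-tuple of independent GUE matrices).
\end{itemize}
There are a finite set $\cQ$ of noncommutative $*$-polynomials and constants $c,N_0>0$ with the following property. For every $N\geq N_0$ and every equivariant $K$-Lipschitz map $f$ such that $|\E[\tr f(W^N)]|\leq K$, one can find $P\in\cQ$ with
$$\P\Big(\norm{f(W^N)-P(W^N)}\geq\varepsilon\Big)\leq e^{-cN}.$$
\end{theorem}

Some comments on the statement are in order.
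\begin{itemize}
\item Condition \eqref{lip} holds if $f$ is Lipschitz for the operator norm, and also if it is Lipschitz for the Hilbert--Schmidt norm. By equivariance and the numerical radius inequality, it holds with constant $2K$ as soon as the single entry $f_{1,1}$ is a $K$-Lipschitz function.
\item Conversely, every $*$-polynomial is equivariant and Lipschitz on $\U_N^d$, uniformly in $N$. Hence the possible limits of equivariant Lipschitz maps form a dense subset of the reduced $C^*$-algebra $C^*_r(\FF_d)$ of the free group, see Proposition \ref{subseq}.
\item An equivariant map is determined by its values on a set of orbits of dimension about $(d-1)N^2$. For $d\geq2$ it can therefore be very far from anything algebraic. Examples covered by the theorem are the nearest point map of an arbitrary conjugation invariant closed convex set, and the flow of an arbitrary equivariant Lipschitz vector field. By Caffarelli's theorem \cite{Caf}, so is the optimal transport map from the GUE to an invariant measure which is more log-concave.
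\end{itemize}

No expansion in $1/N$ can hold in this generality. Outliers are excluded instead by an inequality which bounds the operator norm by the normalized $L^2$ norm. For a map $f$ on $\HH_N^d$ and a GUE tuple $X$, put
$$\opn f=\E\big[\norm{f(X)}^2\big]^{1/2},\qquad \trn f=\E\big[\tr f(X)^*f(X)\big]^{1/2},$$
and let $T_\rho f(A)=\E[f(\rho A+\sqrt{1-\rho^2}\,X)]$ be the Ornstein--Uhlenbeck semigroup.

\begin{theorem}\label{ineq}
There is a universal constant $C$ such that the following holds for all $N$, all $d$ and every equivariant map $f:\HH_N^d\to\M_N(\C)$ with $\trn f<\infty$.
\begin{itemize}
\item If the entries of $f$ are polynomials of degree at most $n$, then
\begin{equation}\label{haag}
\opn f\leq C\,(n+1)^{9/2}\trn f .
\end{equation}
When $n\leq N^{1/9}$, the exponent $9/2$ can be replaced by $3/2$.
\item For $0\leq\rho<1$,
\begin{equation}\label{ultra}
\opn{T_\rho f}\leq C\,(1-\rho)^{-9/2}\trn f .
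\end{equation}
\item If $f$ is $K$-Lipschitz, then
\begin{equation}\label{GN}
\opn f\leq C\Big(\trn f+K^{9/10}\trn f^{1/10}\Big).
\end{equation}
\end{itemize}
\end{theorem}

The limiting versions of \eqref{haag} and \eqref{ultra}, with exponent $3/2$, are classical. They are Haagerup's inequality \cite{Haa} in the form given by Bo\.zejko \cite{Boz}, and the ultracontractivity of the free Ornstein--Uhlenbeck semigroup \cite{Bia,Boz}. The exponent $3/2$ is optimal, as one sees from $\sum_{k\leq n}(k+1)U_k(X_1)$ with $U_k$ the Chebyshev polynomials. As far as we know, no version which is uniform in $N$, $n$ and $d$ was available. It does not follow from strong convergence, because $f$ may contain products of arbitrarily many traces, and the number of its coefficients is unbounded.

The implication goes in the other direction: the proof of Theorem \ref{ineq} uses no result on strong convergence, and it contains the theorem of \cite{HT}. Indeed, let $P$ be self-adjoint, let $\chi$ be the truncation to $[-3,3]$, and let $\phi$ be a smooth compactly supported function vanishing on the limiting spectrum. The map $f=\phi(P(\chi(X)))$ is equivariant and Lipschitz, and $\trn f\to0$ by Voiculescu's theorem. So $\opn f\to0$ by \eqref{GN}.

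The proof of \eqref{haag} writes each GUE matrix as $\ell_i+\ell_i^*$, where $\ell_i$ is a matrix of bosonic creation operators. That such matrices behave like free creation operators is an old observation, see \cite{Shl97} and the recent \cite{Shl26}. Here we prove that they remain almost contractive in $L^4$ on polynomials of moderate degree. This is what allows for products of traces, whose moments are too large for the moment method. We then test $f$ against a Gibbs state, which we approximate by a polynomial of moderate degree. This approximation uses complex hypercontractivity on a lens, a device which we take from Mendel and Naor \cite{MN} and from Eskenazis and Ivanisvili \cite{EI}. The passage to Haar matrices refines the coupling of Collins and Male \cite{CM}.

The first consequence is that weak convergence upgrades itself.

\begin{cor}\label{strong}
Let us fix the following data:
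\begin{itemize}
\item $W^N$ as in Theorem \ref{main}, and its limit $w$, a tuple of free Haar unitaries or a free semicircular system,
\item $F^N=(f_1^N(W^N),\dots,f_r^N(W^N))$, where the maps $f_j^N$ are equivariant and $K$-Lipschitz, and $|\E[\tr f^N_j(W^N)]|\leq K$,
\item $Y^M$ a uniformly bounded tuple of deterministic matrices of size $M=e^{o(N)}$.
\end{itemize}
Along some subsequence, $F^N$ converges strongly, almost surely, to a tuple of elements of $C^*(w)$. If $F^N$ converges in distribution to $y$, in probability, then it converges strongly to $y$ almost surely. In that case, for every $*$-polynomial $Q$, almost surely,
\begin{equation}\label{tens}
\norm{Q(F^N\otimes I_M,I_N\otimes Y^M)}-\norm{Q(y\otimes I_M,1\otimes Y^M)}\longrightarrow0 .
\end{equation}
\end{cor}

The problem of adding tensor coefficients for implicitly defined models is raised in \cite{JNP}. For operator norms, Equation \eqref{tens} settles it for every equivariant Lipschitz image of the GUE. Next, since \eqref{GN} is polynomial in $K$, we get a statement at finite $N$ which does not refer to any limit.

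\begin{cor}\label{outl}
There is a universal $c>0$ such that the following holds. Let $f:\HH_N^d\to\HH_N$ be equivariant and $K$-Lipschitz, $x\in\R$ and $0<\varepsilon\leq K$. At least one of these two statements is true:
\begin{itemize}
\item the expected number of eigenvalues of $f(X)$ in $[x-\varepsilon,x+\varepsilon]$ is at least $c\,(\varepsilon/K)^{18}N$,
\item the probability that $f(X)$ has an eigenvalue in $[x-\varepsilon/4,x+\varepsilon/4]$ is at most $e^{-cN\varepsilon^2/K^2}$.
\end{itemize}
Moreover, let $f^N$ be equivariant $K$-Lipschitz maps with Hermitian values. For both choices of $W^N$, the largest gap between consecutive eigenvalues of $f^N(W^N)$ tends to $0$ almost surely.
\end{cor}

In particular, for large $N$ there is no way to attach a nontrivial subspace of $\C^N$ to most tuples of unitary matrices, equivariantly and with a bounded Lipschitz constant. Our last application concerns dynamics. It includes the Langevin dynamics of every invariant potential with bounded Hessian, convex or not.

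\begin{cor}\label{sde}
Let $b^N:\HH_N^d\to\HH_N^d$ be equivariant, with $|b^N(A)-b^N(B)|\leq L|A-B|$ and $|b^N(0)|\leq L\sqrt N$. Let $B^N$ be a $d$-tuple of independent Hermitian Brownian motions, normalized so that $B_1^N$ is a GUE tuple, and let
$$dZ_t^N=b^N(Z_t^N)\,dt+dB_t^N,\qquad Z_0^N=0 .$$
Fix $t>0$. Then $Z_t^N$ converges strongly along a subsequence. If it converges in distribution in probability, then it converges strongly almost surely, and \eqref{tens} holds with $F^N=Z_t^N$.
\end{cor}

Let us also say what is not proved. Deterministic matrices only appear in the second leg of the tensor product, whereas \cite{CM,Par} allow them in the first. Theorem \ref{main} is obtained by compactness, although Proposition \ref{jackson} gives a rate for the GUE. We do not claim that the exponent $9/2$ is optimal. Finally, nothing is said about the equilibrium measure of a non-convex potential, unless it is known to be a Lipschitz image of the GUE.

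Section \ref{frame} collects the definitions and the results that we quote. Section \ref{prelim} contains four lemmas which do not use equivariance. Theorems \ref{ineq} and \ref{main} are proved in Section \ref{proofs}, and the corollaries in Section \ref{cons}.

\section*{List of notations}

\begin{itemize}
\item $\norm\cdot$: the operator norm. For a tuple, the largest of the norms of its entries.
\item $|\cdot|$: the norm of a Hilbert space. For matrices and tuples, $|A|^2=\sum_i\Tr A_i^*A_i$.
\item $\norm F_p=\E[|F|^p]^{1/p}$, for $F$ with values in a Hilbert space. Thus $\norm f_2=\sqrt N\trn f$.
\item $X,X'$: independent GUE tuples, and $X_\theta=X\cos\theta+X'\sin\theta$.
\item $u,s$: a $d$-tuple of free Haar unitaries and a free semicircular system.
\item $X_v=X_{i_1}\cdots X_{i_j}$ and $\ell_v=\ell_{i_1}\cdots\ell_{i_j}$, for a word $v=i_1\dots i_j$ of length $|v|=j$.
\item $\nabla$, $T_z$, $\Pi_n$: the gradient, the semigroup and the projection of Subsection \ref{gauss}.
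\item $\partial_{i,ab}$, $\ell$, $\ell^*$: the operators of Subsection \ref{creation}.
\item $C,c$: positive constants, universal unless they carry an index or we say otherwise.
\end{itemize}

\section{Framework and standard properties}\label{frame}

\subsection{Free probability}

All our $C^*$-algebras carry a faithful trace $\tau$. A sequence of tuples of matrices $A^N$ converges in distribution to $a$ if $\tr P(A^N)\to\tau(P(a))$ for every $*$-polynomial $P$. It converges strongly if in addition $\norm{P(A^N)}\to\norm{P(a)}$. By faithfulness, two tuples with the same distribution generate isomorphic $C^*$-algebras.

The algebra $C^*(u)=C^*_r(\FF_d)$ has no nontrivial projection \cite{PV}. The same is true of $C^*(s)$, since $s_i$ can be realized as a continuous function of $u_i$. In both algebras the spectrum of a self-adjoint element is therefore an interval.

\subsection{Random matrix models}

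Let $(E_\alpha)$ be an orthonormal basis of $\HH_N$. A GUE tuple is $X_i=N^{-1/2}\sum_\alpha g_{i,\alpha}E_\alpha$, $1\leq i\leq d$, where the $g_{i,\alpha}$ are independent standard Gaussian variables. The moments of $\norm{X_i}$ are bounded uniformly in $N$, and $\P(\norm{X_i}>3)\leq Ce^{-cN}$. If $\Phi$ is real and $K$-Lipschitz for $|\cdot|$, and $m$ is its mean or a median, then
\begin{equation}\label{conc}
\P(\Phi(X)\geq m+t)\leq e^{-Nt^2/2K^2},\qquad \P(\Phi(U^N)\geq m+t)\leq Ce^{-cNt^2/K^2}.
\end{equation}
For the second bound see \cite[Theorem 5.17]{Mec}. The first one also holds for countably many GUE matrices. We will use the following theorem only in Subsection \ref{pfmain} and Section \ref{cons}.

\begin{theorem}[\cite{HT,CM}, and {\cite[Corollary 1.2 and Remark 1.6]{CGH}}]\label{known}
Almost surely, $W^N$ converges strongly to $w$. More generally, if $P_N$ are $*$-polynomials of bounded degree with coefficients in $\M_M(\C)$, $M=e^{o(N)}$, then $\norm{P_N(W^N)}=(1+o(1))\norm{P_N(w)}$ almost surely.
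\end{theorem}

Let $G$ be the distribution function of the semicircle law. For $\omega\in\{1,-1\}$ we set
$$\kappa_\omega(t)=\omega\,e^{2\pi\mathrm iG(t)} .$$
This function is $2$-Lipschitz and sends the semicircle law to the uniform measure on the circle $\T$. By diagonalizing $A$ and $B$, one has $|\kappa_\omega(A)-\kappa_\omega(B)|\leq2|A-B|$ for Hermitian matrices.

\begin{lemma}\label{coupling}
For each $\omega$, there is a coupling of $U^N$ and $X$ with $\E|U^N-\kappa_\omega(X)|\leq Cd\sqrt{\ln(2N)/N}$.
\end{lemma}

\begin{proof}
It is enough to take $d=1$. The expected $W_2$ distance from the empirical measure to its limit is at most $C\sqrt{\ln(2N)}/N$, for the GUE by \cite{Dal} and for a Haar unitary matrix by \cite{MM}. Sample the two spectra independently, and match the eigenvalues of $U^N$ optimally with those of $\kappa_\omega(X)$. Then conjugate both diagonal matrices by the same independent Haar unitary matrix. The resulting distance is $\sqrt N$ times the $W_2$ distance between the two empirical measures.
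\end{proof}

\subsection{Gaussian space and equivariant polynomials}\label{gauss}

Let $F$ be a function of $X$ with values in a finite dimensional complex Hilbert space $\cH$. We denote by $\nabla F$ its gradient in the variables $g_{i,\alpha}$, and by $F=\sum_kF_k$ its expansion in Hermite polynomials. We set $\Pi_nF=\sum_{k\leq n}F_k$ and $T_zF=\sum_kz^kF_k$ for $|z|\leq1$. Then
$$T_{\cos\theta}F(X)=\E[F(X_\theta)\,|\,X],\qquad \Var(F)\leq\norm{\nabla F}_2^2 ,$$
and $\norm{\nabla F}_2^2\leq n\norm F_2^2$ if $F$ has degree at most $n$. Conjugation acts orthogonally on $\HH_N^d$. So if $f$ is equivariant then so is each $f_k$, and $\E[f(X)]$ is a scalar matrix.

\begin{theorem}[Weissler \cite{Wei}]\label{weiss}
If $|1-z^2|\leq2(1-|z|^2)$, then $\norm{T_zF}_4\leq\norm F_4$.
\end{theorem}

This is the case $p=q=4$ of complex hypercontractivity, usually stated for $\cH=\C$. It extends to any $\cH$ because $\E|\langle\gamma,x\rangle|^4=2|x|^4$ for a standard complex Gaussian vector $\gamma$.

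\begin{theorem}[Procesi \cite{Pro}]\label{proc}
The equivariant polynomial maps $\HH_N^d\to\M_N(\C)$ of degree at most $n$ are spanned by the maps $\Tr(X_{v_1})\cdots\Tr(X_{v_k})X_{v_0}$ with $|v_0|+\dots+|v_k|\leq n$.
\end{theorem}

\section{Preliminary work}\label{prelim}

The first lemma combines Bernstein's inequality with the usual Gaussian rotation. We refer to \cite{EI} for more on inequalities of this kind.

\begin{lemma}\label{bern}
Let $F$ be a polynomial of degree at most $m$. If it takes values in $\cH$, then $\norm{\nabla F}_4\leq m\norm F_4$. If it takes values in $\M_N(\C)$, then for $\theta\geq0$,
$$\E\big[\norm{F(X_\theta)-F(X)}^2\big]^{1/2}\leq m\theta\opn F .$$
\end{lemma}

\begin{proof}
The map $\theta\mapsto F(X_\theta)$ is a trigonometric polynomial of degree at most $m$. We view it as taking values in $L^4(\cH)$, or in $L^2(\M_N(\C),\norm\cdot)$. Its norm does not depend on $\theta$. By Bernstein's inequality, the norm of its derivative is at most $m$ times this constant, which gives the second claim. The derivative at $0$ is $\sum g'_{i,\alpha}\,\partial F/\partial g_{i,\alpha}$, and its second moment given $X$ is $|\nabla F|^2$. Jensen's inequality then gives the first claim.
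\end{proof}

\begin{lemma}\label{approx}
Let $F\in L^4(\cH)$, $0<\theta\leq1$ and $m\geq0$. There is a polynomial $Z$ of degree at most $m$ such that
$$\norm{T_{\cos\theta}F-Z}_4\leq8\theta^{-3}e^{-m\theta^3/8}\norm F_4 .$$
\end{lemma}

\begin{proof}
For $|\zeta|<1$, let $\nu=\big(\frac{1-\zeta}{1+\zeta}\big)^{2/3}$ and $\varphi(\zeta)=\frac{1-\nu}{1+\nu}$. Then $|\arg\nu|<\pi/3$, and $z=\varphi(\zeta)$ satisfies
$$|1-z^2|=\frac{4|\nu|}{|1+\nu|^2}\leq\frac{8\,\mathrm{Re}\,\nu}{|1+\nu|^2}=2(1-|z|^2).$$
The map $\zeta\mapsto T_{\varphi(\zeta)}F$ is holomorphic with values in $L^2$. Write it as $\sum_k\zeta^kq_k$. Since $\varphi(0)=0$, the coefficient $q_k$ is a linear combination of $F_0,\dots,F_k$, so it is a polynomial of degree at most $k$. Cauchy's formula and Theorem \ref{weiss} give $\norm{q_k}_4\leq\norm F_4$.

Now $\cos\theta=\varphi(r)$ where $\frac{1-r}{1+r}=\tan^3(\theta/2)$. Thus $0<r\leq1-\theta^3/8$, and we take $Z=\sum_{k\leq m}r^kq_k$.
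\end{proof}

The next lemma says that a Lipschitz map is stable under noise, in operator norm.

\begin{lemma}\label{noise}
Let $f$ be a $K$-Lipschitz function of finitely or countably many GUE matrices, with values in $\M_N(\C)$. For $t\geq0$,
\begin{equation}\label{net}
\P\big(\norm{f-\E f}\geq2Kt\big)\leq9^{4N}e^{-Nt^2/2}.
\end{equation}
In particular $\E[\norm{f-\E f}^4]\leq CK^4$. Moreover $\opn{f-T_{\cos\theta}f}\leq CK\theta$ for $0\leq\theta\leq\pi/2$.
\end{lemma}

\begin{proof}
The unit sphere of $\C^N$ has a $1/4$-net with at most $9^{2N}$ points, and $\norm A\leq2\max\mathrm{Re}\langle a,Ab\rangle$ over $a,b$ in this net. So \eqref{net} follows from \eqref{conc}. For the last claim, write
$$X=Y\cos\tfrac\theta2-Y'\sin\tfrac\theta2,\qquad X_\theta=Y\cos\tfrac\theta2+Y'\sin\tfrac\theta2,$$
where $Y,Y'$ are independent GUE tuples. Given $Y$, the difference $f(X)-f(X_\theta)$ is an odd and $K\theta$-Lipschitz function of $Y'$. We apply \eqref{net} to it and conclude by Jensen's inequality.
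\end{proof}

Finally we need a state which almost attains the norm of a matrix and depends regularly on it. For $A\in\M_N(\C)$, let $\widetilde A=\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$. Its largest eigenvalue is $\norm A$.

\begin{lemma}\label{gibbs}
There is a map $S:\M_N(\C)\to\HH_{2N}$ such that for all $A,B$,
$$|S(A)|^2=\norm A,\qquad\Tr\big(S(A)\widetilde AS(A)\big)\geq\tfrac12\norm A^2,\qquad|S(A)-S(B)|^2\leq6\ln(2N)\norm{A-B}.$$
\end{lemma}

\begin{proof}
For $H\in\HH_{2N}$, let $\sigma(H)=e^H/\Tr e^H$. Its entropy is at most $\ln(2N)$, so
$$\Tr(\sigma(H)H)\geq\lambda_{\max}(H)-\ln(2N).$$
Let $\norm\cdot_{S^1}$ be the trace norm. Pinsker's inequality, applied in both directions, gives
$$\norm{\sigma(H)-\sigma(H')}_{S^1}^2\leq\Tr\big((\sigma(H)-\sigma(H'))(H-H')\big).$$
Hence $\norm{\sigma(H)-\sigma(H')}_{S^1}\leq\norm{H-H'}$.

Put $\beta=2\ln(2N)$, $R(A)=\norm A\sigma(\beta\widetilde A/\norm A)$, $R(0)=0$ and $S=R^{1/2}$. The first two properties follow. Since $\norm B\,\big\Vert A/\norm A-B/\norm B\big\Vert\leq2\norm{A-B}$, we have
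$$\norm{R(A)-R(B)}_{S^1}\leq(1+2\beta)\norm{A-B}.$$
The third property follows from the Powers--St\o rmer inequality $|S(A)-S(B)|^2\leq\norm{R(A)-R(B)}_{S^1}$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{ineq}}\label{proofs}

\subsection{Creation operators in finite dimension}\label{creation}

Set $\partial_{i,ab}=\sum_\alpha(E_\alpha)_{ba}\,\partial/\partial g_{i,\alpha}$. As $(E_\alpha)$ is also an orthonormal basis of $\M_N(\C)$, we have $\sum_{i,a,b}|\partial_{i,ab}F|^2=|\nabla F|^2$. Taking adjoints in $L^2$, we also have
$$\overline{\partial_{i,ab}F}=\partial_{i,ba}\overline F,\qquad\partial_{i,ab}^*=\sqrt N(X_i)_{ab}-\partial_{i,ba},\qquad[\partial_{i,ab},\partial^*_{j,a'b'}]=\mathbf 1_{(i,a,b)=(j,a',b')}.$$
For $F=(F_a)_{a\leq N}$ with values in $\C^N\otimes\cH$, define
$$(\ell_iF)_a=\frac1{\sqrt N}\sum_b\partial^*_{i,ab}F_b,\qquad(\ell_i^*F)_a=\frac1{\sqrt N}\sum_b\partial_{i,ba}F_b .$$
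These operators are adjoint to each other, and $\ell_i+\ell_i^*$ is the multiplication by $X_i$. We write $\ell^*F=(\ell_i^*F)_{i\leq d}$, and $\ell Y=\sum_i\ell_iY_i$ for $Y=(Y_i)_{i\leq d}$.

On a matrix-valued map, these operators act column by column. In that case
$$\ell_i^*h=N^{-1/2}\sum_\alpha E_\alpha\,\partial h/\partial g_{i,\alpha}.$$
This expression does not depend on the choice of the basis, so $\ell_i^*$ and $\ell_i$ preserve equivariance.

\begin{lemma}\label{L2}
Let $Y$ and the scalar function $\psi$ be smooth, with derivatives of polynomial growth. Then
$$\Big|\norm{\ell Y}_2^2-\norm Y_2^2\Big|\leq\frac1N\norm{\nabla Y}_2^2,\qquad|\ell(\psi Y)-\psi\,\ell Y|\leq\frac1{\sqrt N}|\nabla\psi|\,|Y| .$$
\end{lemma}

\begin{proof}
The commutation relations give
$$\norm{\ell Y}_2^2=\norm Y_2^2+\frac1N\sum_{a,i,b,j,b'}\E\big\langle\partial_{j,ab'}Y_{i,b},\,\partial_{i,ab}Y_{j,b'}\big\rangle .$$
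Besides, the coordinate $a$ of $\ell(\psi Y)-\psi\,\ell Y$ is $-N^{-1/2}\sum_{i,b}(\partial_{i,ba}\psi)Y_{i,b}$. Both bounds follow from the Cauchy--Schwarz inequality.
\end{proof}

Thus $\ell$ is almost an isometry of $L^2$ in low degree. The following bound in $L^4$ will be applied many times in a row, so it matters that its constant is close to $1$.

\begin{lemma}\label{L4}
If $F$ is a polynomial of degree at most $m$, then $\norm{\ell^*F}_4\leq(1+3m/\sqrt N)\norm F_4$.
\end{lemma}

\begin{proof}
Let $H=\ell^*F$ and $\psi=(|H|^2+\epsilon)^{1/2}$, so that $|H|\leq\psi$ and $|\nabla\psi|\leq|\nabla H|$. By duality and the second bound of Lemma \ref{L2},
$$\E[\psi^2|H|^2]=\E\langle F,\ell(\psi^2H)\rangle\leq\E\big[|F|\,\psi\,|\ell(\psi H)|\big]+N^{-1/2}\,\E\big[|F|\,\psi^2\,|\nabla H|\big].$$
By the first bound and $|\nabla(\psi H)|\leq2\psi|\nabla H|$,
$$\norm{\ell(\psi H)}_2\leq\norm\psi_4^2+2N^{-1/2}\norm\psi_4\norm{\nabla H}_4 .$$
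We apply H\"older's inequality and let $\epsilon\to0$. This yields
$$\norm H_4^4\leq\norm F_4\norm H_4^2\Big(\norm H_4+3N^{-1/2}\norm{\nabla H}_4\Big).$$
Finally $\norm{\nabla H}_4\leq m\norm H_4$ by Lemma \ref{bern}.
\end{proof}

Equivariance enters the proof of \eqref{haag} through the next lemma only.

\begin{lemma}\label{decomp}
Let $h$ be an equivariant polynomial of degree at most $n$, with $4n^2\leq N$. There are conjugation invariant scalar polynomials $c_v$ and $c'_v$ such that
\begin{align}
h&=\sum_{|v|\leq n}\ell_v(c_vI_N),&\sum_v\E|c_v|^2&\leq2\trn h^2,\label{dec1}\\
h&=\sum_{|v|\leq n}c'_vX_v,&\sum_v\E|c'_v|^2&\leq C_{n,d}\trn h^2.\label{dec2}
\end{align}
\end{lemma}

\begin{proof}
The case $n=0$ is clear. We first claim that
\begin{equation}\label{step}
h=cI_N+\ell Y,
\end{equation}
where $c$ is invariant of degree at most $n$, and the $Y_i$ are equivariant of degree at most $n-1$. Indeed, Theorem \ref{proc} gives $h=c'I_N+\sum_iX_iY'_i=c'I_N+\ell Y'+\sum_i\ell_i^*Y_i'$. The last sum is equivariant of smaller degree, so the claim follows by induction.

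We have $\norm{\ell^*(cI_N)}_2^2=N^{-1}\norm{\nabla c}_2^2\leq nN^{-2}\norm{cI_N}_2^2$, and $\norm{\ell Y}_2^2\geq(1-n/N)\norm Y_2^2$ by Lemma \ref{L2}. Expanding the square in \eqref{step}, we obtain
\begin{equation}\label{pyth}
\norm h_2^2\geq\Big(1-\frac{2n}N\Big)\Big(\norm{cI_N}_2^2+\norm Y_2^2\Big).
\end{equation}
We now apply \eqref{step} to each $Y_i$, and so on. After $n$ steps only scalar matrices remain. Since $(1-2n/N)^n\geq1/2$, this proves \eqref{dec1}.

For \eqref{dec2}, rewrite \eqref{step} as $h=cI_N+\sum_iX_iY_i-\sum_i\ell_i^*Y_i$. By Lemma \ref{L2} and duality, $\norm{\ell_i^*Y_i}_2\leq\sqrt2\norm{Y_i}_2$. The maps $Y_i$ and $\ell_i^*Y_i$ are therefore equivariant, of degree at most $n-1$, and bounded in $L^2$ by $C\norm h_2$. We conclude by induction on $n$.
\end{proof}

We can now prove Haagerup's inequality against test vectors of moderate degree. These need not be equivariant.

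\begin{prop}\label{bilin}
Let $n,m\geq1$ satisfy $2(n+1)m\leq\sqrt N$. Let $h$ be an equivariant polynomial of degree at most $n$. Let $\xi,\eta$ be polynomials of degree at most $m$, with values in the matrices of size $N\times N'$. Then
$$\big|\E[\Tr(\xi^*h\,\eta)]\big|\leq9\,(n+1)^{3/2}\trn h\norm\xi_4\norm\eta_4 .$$
\end{prop}

\begin{proof}
We use \eqref{dec1} and move the creation operators to the other side of the scalar product. This gives
\begin{equation}\label{pair}
\E[\Tr(\xi^*h\,\eta)]=\sum_{|v|\leq n}\E\big[\overline{\Gamma_v}\,c_v\big],
\end{equation}
where, for $v=i_1\dots i_j$,
$$\Gamma_v=\Tr\big(\ell_{i_j}^*\cdots\ell_{i_1}^*(\xi\eta^*)\big)=N^{-j/2}\sum_{e,b_0,\dots,b_j}\partial_{i_1,b_0b_1}\cdots\partial_{i_j,b_{j-1}b_j}\big(\xi_{b_0e}\,\overline{\eta_{b_je}}\big).$$
We fix $j$ and bound $\E\sum_{|v|=j}|\Gamma_v|^2$. Let $\delta=m/\sqrt N$.

\textbf{Step 1: chains of derivatives.} For $p\geq1$, let $D_pF$ be the family indexed by $(i_1,\dots,i_p,y,x)$ whose entries are
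$$N^{-p/2}\sum_{b_1,\dots,b_{p-1}}\partial_{i_1,yb_1}\partial_{i_2,b_1b_2}\cdots\partial_{i_p,b_{p-1}x}F .$$
We have $|D_1F|=N^{-1/2}|\nabla F|$, and $D_{p+1}F$ is obtained from $D_pF$ by applying $\ell^*$ in the index $x$. By Lemmas \ref{bern} and \ref{L4}, if $F$ has degree at most $m$, then
\begin{equation}\label{Dp}
\norm{D_pF}_4\leq\delta\,(1+3\delta)^{p-1}\norm F_4 .
\end{equation}

\textbf{Step 2: the Leibniz rule.} We have $\Gamma_v=\sum_J\Gamma_v^J$, where $J\subset\{1,\dots,j\}$ is the set of the derivatives which act on $\xi$. Cut $\{1,\dots,j\}$ into consecutive intervals of lengths
$$p_0,\ q_1,\ p_1,\ \dots,\ q_t,\ p_t,\ q_{t+1},$$
where those of length $p_k$ form $J$ and those of length $q_k$ form its complement. We allow $p_0$ and $q_{t+1}$ to be zero, and require the other lengths to be positive. This describes each $J$ exactly once, and at most $(j+1)^{2t+1}$ sets have a given value of $t$. Put
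$$\Xi=D_{p_t}\cdots D_{p_1}(\ell^*)^{p_0}\xi,\qquad\Theta=D_{q_1}\cdots D_{q_t}(\ell^*)^{q_{t+1}}\eta .$$
Call $x_0,y_1,x_1,\dots,y_t,x_t$ the indices $b_k$ which sit between two consecutive intervals. All the other indices $b_k$ are summed inside one interval. The derivatives commute, and complex conjugation reverses a chain. Hence
$$\Gamma_v^J=\sum_{e,x_0,y_1,\dots,y_t,x_t}\Xi_{e,\,x_0,\,(y_1,x_1),\dots,(y_t,x_t)}\ \overline{\Theta_{e,\,x_t,\,(y_t,x_{t-1}),\dots,(y_1,x_0)}}\ .$$
Here the letters of $v$ in $J$ select the component of $\Xi$, and the other letters select the component of $\Theta$. Every remaining index appears exactly once in each factor. The Cauchy--Schwarz inequality thus gives $\sum_{|v|=j}|\Gamma_v^J|^2\leq|\Xi|^2|\Theta|^2$ pointwise.

\textbf{Step 3: summation.} By \eqref{Dp} and Lemma \ref{L4}, $\norm\Xi_4\norm\Theta_4\leq\delta^{2t}(1+3\delta)^j\norm\xi_4\norm\eta_4$. As $(j+1)\delta\leq1/2$,
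$$\Big(\E\sum_{|v|=j}|\Gamma_v|^2\Big)^{1/2}\leq e^{3/2}\sum_{t\geq0}(j+1)^{2t+1}\delta^{2t}\norm\xi_4\norm\eta_4\leq6(j+1)\norm\xi_4\norm\eta_4 .$$
We insert this in \eqref{pair} and use \eqref{dec1}, together with $\sum_{j\leq n}(j+1)^2\leq(n+1)^3$ and $6\sqrt2\leq9$.
\end{proof}

\subsection{Proof of Theorem \ref{ineq}}

\begin{proof}
\textbf{Part 1: Equation \eqref{haag}.} We always have $\opn f\leq\sqrt N\trn f$. This proves the claim when $n>N^{1/9}$, and when $N$ is smaller than a universal constant. The case $n=0$ is trivial. So we assume that $1\leq n\leq N^{1/9}$ and that $N$ is large.

Let $\Lambda=\opn f$ and $S_0=S(f(X))$, with $S$ as in Lemma \ref{gibbs}. Then
\begin{equation}\label{S0}
\norm{S_0}_4=\Lambda^{1/2},\qquad\E\big[\Tr(S_0\widetilde fS_0)\big]\geq\tfrac12\Lambda^2 .
\end{equation}
Take $\theta=(2400\,n\ln(2N))^{-1}$. By Jensen's inequality and Lemmas \ref{gibbs} and \ref{bern},
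$$\norm{S_0-T_{\cos\theta}S_0}_4\leq\norm{S(f(X))-S(f(X_\theta))}_4\leq\big(6\ln(2N)\,n\theta\Lambda\big)^{1/2}=\tfrac1{20}\Lambda^{1/2}.$$
Let $m=\lceil8\theta^{-3}\ln(160\,\theta^{-3})\rceil$. Lemma \ref{approx} then provides a polynomial $Z$ of degree at most $m$, with values in $\M_{2N}(\C)$, such that
$$\norm{Z-S_0}_4\leq\tfrac1{10}\Lambda^{1/2}.$$
By H\"older's inequality,
$$\Big|\E\big[\Tr(Z^*\widetilde fZ)-\Tr(S_0\widetilde fS_0)\big]\Big|\leq\Lambda\norm{Z-S_0}_4\big(\norm Z_4+\norm{S_0}_4\big)\leq0.21\,\Lambda^2 .$$
Let $\xi$ consist of the first $N$ rows of $Z$, and $\eta$ of the last $N$ rows. Then $\Tr(Z^*\widetilde fZ)=2\,\mathrm{Re}\Tr(\xi^*f\eta)$. Moreover
$$2(n+1)m\leq Cn^4\ln^4(2N)\leq\sqrt N$$
for $N$ large, so Proposition \ref{bilin} applies. Together with \eqref{S0}, it gives
$$0.29\,\Lambda^2\leq18\,(n+1)^{3/2}\trn f\times1.21\,\Lambda .$$
Hence $\Lambda\leq76\,(n+1)^{3/2}\trn f$.

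\textbf{Part 2: Equation \eqref{ultra}.} For $j\geq1$, the block $\sum_{2^{j-1}\leq k<2^j}\rho^kf_k$ is an equivariant polynomial of degree less than $2^j$. Its norm $\trn\cdot$ is at most $\rho^{2^{j-1}}\trn f$. By Part 1,
$$\opn{T_\rho f}\leq C\Big(1+\sum_{j\geq1}2^{9j/2}\rho^{2^{j-1}}\Big)\trn f\leq C(1-\rho)^{-9/2}\trn f .$$

\textbf{Part 3: Equation \eqref{GN}.} For $0<\theta\leq1$, Lemma \ref{noise} and Part 2 give
$$\opn f\leq\opn{f-T_{\cos\theta}f}+\opn{T_{\cos\theta}f}\leq CK\theta+C\theta^{-9}\trn f .$$
We choose $\theta=\min\{1,(\trn f/K)^{1/10}\}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{pfmain}

We begin with a quantitative statement for the GUE.

\begin{prop}\label{jackson}
Let $n\geq2$ and $N\geq4n^2$. Let $f:\HH_N^d\to\M_N(\C)$ be equivariant and $K$-Lipschitz, with $|\E[\tr f(X)]|\leq K$. There is a noncommutative polynomial $P$ of degree at most $n$, with coefficients bounded by $C_{n,d}K$, such that
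$$\opn{f-P}\leq CK\sqrt{\frac{\ln n}n}+C_{n,d}\,KN^{-1/4}.$$
\end{prop}

\begin{proof}
Let $\rho=n^{-12/n}$, $g=T_\rho f$ and $h=\Pi_ng$. The map $g$ is equivariant and $K$-Lipschitz. Lemma \ref{noise} gives
$$\trn f\leq CK,\qquad\E[\norm{g(X)}^4]\leq CK^4,\qquad\opn{f-g}\leq CK\sqrt{\ln(n)/n}.$$
Since $g-h=T_{\sqrt\rho}\,T_{\sqrt\rho}(f-\Pi_nf)$, Equation \eqref{ultra} gives
$$\opn{g-h}\leq C(1-\sqrt\rho)^{-9/2}\rho^{n/2}\trn f\leq CKn^{-3/2}.$$

It remains to remove the traces from $h$. Write $h=\sum_vc'_vX_v$ as in \eqref{dec2}, and let $P=\sum_v\E[c_v']X_v$. The map $h-P$ has degree at most $n$, so it is orthogonal to $g-h$. Therefore
$$\trn{h-P}^2=\E\big[\tr\big((g-P)^*(h-P)\big)\big]=\sum_{|v|\leq n}\E\big[\Phi_v\,(c_v'-\E c_v')\big],\qquad\Phi_v=\tr\big((g-P)^*X_v\big).$$
The local Lipschitz constant of $\Phi_v$ for $|\cdot|$ is at most $C_{n,d}(K+\norm{g(X)})(1+\norm X)^{2n}$. The Poincar\'e inequality thus gives $\Var(\Phi_v)\leq C_{n,d}K^2/N$. Hence $\trn{h-P}^2\leq C_{n,d}K^2N^{-1/2}$, and we conclude by applying \eqref{haag} to $h-P$.
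\end{proof}

Lemma \ref{coupling} will turn this into an approximation of $f(U^N)$ by polynomials in the logarithms of the $U_i^N$. These are discontinuous functions of the $U_i^N$. To remove the discontinuity, we compare two different cuts of the circle.

Let $\kappa_\omega^{-1}:\T\setminus\{\omega\}\to(-2,2)$ be the inverse of $\kappa_\omega$. In the von Neumann algebra generated by $u$, the elements $s_i^\omega=\kappa_\omega^{-1}(u_i)$ form a free semicircular system, and $\kappa_\omega(s_i^\omega)=u_i$.

\begin{lemma}\label{cuts}
One has $C^*(s^{1})\cap C^*(s^{-1})=C^*(u)$.
\end{lemma}

\begin{proof}
Let $\mathcal B_\omega\subset L^\infty(\T)$ be the algebra of functions which are continuous away from $\omega$ and have one-sided limits at $\omega$. Then $C^*(s^\omega)$ is the closed span of $1$ and of the reduced words $\phi_1(u_{i_1})\cdots\phi_j(u_{i_j})$, where $i_k\neq i_{k+1}$ and the $\phi_k\in\mathcal B_\omega$ are centered.

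Choose continuous functions $0\leq\chi_k\leq1$ on $\T$, equal to $1$ near the point $1$, whose supports shrink to this point. Define
$$\Psi_k(\phi)=(1-\chi_k)\,\phi+\chi_k\,\frac{\int\chi_k\phi}{\int\chi_k}.$$
This is a unital completely positive map of $L^\infty(\T)$ which preserves the integral. It sends $\mathcal B_1$ into $C(\T)$. If $\phi\in\mathcal B_{-1}$, then $\Psi_k(\phi)\to\phi$ uniformly.

By \cite{Cho,BD}, applying $\Psi_k$ to each letter of a reduced word defines a contraction $\widehat\Psi_k$ of the reduced free product of $d$ copies of $L^\infty(\T)$. It sends $C^*(s^1)$ into $C^*(u)$, and it converges pointwise in norm to the identity on $C^*(s^{-1})$. An element $x$ of the intersection is thus the limit of the elements $\widehat\Psi_k(x)\in C^*(u)$. The other inclusion is clear.
\end{proof}

\begin{prop}\label{subseq}
Let $f^N$ be equivariant $K$-Lipschitz maps, defined for infinitely many $N$, such that $\E[\tr f^N(W^N)]$ is bounded. There are a subsequence and an element $x\in C^*(w)$ such that for every $*$-polynomial $P$, in probability,
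\begin{equation}\label{lim}
\norm{f^N(W^N)-P(W^N)}\to\norm{x-P(w)},\qquad\tr\big(f^N(W^N)P(W^N)\big)\to\tau(xP(w)).
\end{equation}
\end{prop}

\begin{proof}
We may increase $K$ so that it bounds the means.

\textbf{Step 1: GUE matrices.} Let $\varepsilon_n=CK\sqrt{\ln(n)/n}$. For each $n$, the polynomials given by Proposition \ref{jackson} stay in a compact set. A diagonal extraction provides a subsequence and polynomials $Q_n$ such that $\limsup_N\opn{f^N-Q_n}\leq\varepsilon_n$ for every $n$. By Theorem \ref{known},
$$\norm{Q_n(s)-Q_{n'}(s)}\leq\varepsilon_n+\varepsilon_{n'}.$$
So $Q_n(s)$ converges to some $x\in C^*(s)$. Both limits in \eqref{lim} hold with $Q_n$ and $Q_n(s)$ in place of $f^N$ and $x$. Letting $n\to\infty$, we get \eqref{lim}. By uniform approximation on $[-3,3]$, it remains true when $P$ is a polynomial in continuous functions of the $X_i$.

\textbf{Step 2: Haar unitary matrices.} For $\omega=\pm1$, the map $f^N\circ\kappa_\omega$ is equivariant and $2K$-Lipschitz on $\HH_N^d$. In the coupling of Lemma \ref{coupling},
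$$\E\norm{f^N(U^N)-f^N(\kappa_\omega(X))}\to0,\qquad\E\norm{P(U^N)-P(\kappa_\omega(X))}\to0 .$$
We apply Step 1 twice, realizing the semicircular system as $s^\omega$. Along a common subsequence, we obtain elements $x_\omega\in C^*(s^\omega)$ for which \eqref{lim} holds with $W^N=U^N$ and $x=x_\omega$. The second limit shows that $\tau(x_1P(u))=\tau(x_{-1}P(u))$ for every $P$. Hence $x_1=x_{-1}$, and this element belongs to $C^*(u)$ by Lemma \ref{cuts}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P_1,P_2,\dots$ enumerate the $*$-polynomials with coefficients in $\mathbb Q[\mathrm i]$. We claim that there is an integer $k$ such that, for every $N\geq k$ and every $f$ as in the theorem, some $j\leq k$ satisfies
$$\P\big(\norm{f(W^N)-P_j(W^N)}\leq\varepsilon/2\big)\geq3/4 .$$
If not, pick for each $k$ a counterexample in a dimension $N_k\geq k$, and apply Proposition \ref{subseq} to this sequence. Some $P_j$ satisfies $\norm{x-P_j(w)}<\varepsilon/2$, which contradicts \eqref{lim}. We set $\cQ=\{P_1,\dots,P_k\}$.

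In the unitary case, $\norm{f-P_j}$ is a Lipschitz function whose constant only depends on $K$ and $\cQ$. The theorem then follows from \eqref{conc}. In the GUE case we apply \eqref{conc} to $\norm{f(X)-P_j(\chi(X))}$, where $\chi$ is the truncation to $[-3,3]$. This is enough because $\P(\chi(X)\neq X)\leq Cd\,e^{-cN}$.
\end{proof}

\section{Consequences of Theorems \ref{main} and \ref{ineq}}\label{cons}

\subsection{Proof of Corollary \ref{strong}}

By Theorem \ref{main} and the Borel--Cantelli lemma, $F^N$ has the following property.
\begin{itemize}
\item[(A)] For every $k$, there are deterministic $r$-tuples of polynomials $P_k^N$, which range over a finite set as $N$ varies, such that almost surely $\norm{F^N-P_k^N(W^N)}\leq1/k$ for $N$ large enough.
\end{itemize}
We will use nothing else. The argument is unchanged if $W^N$ is a countable family of independent GUE matrices, as each polynomial involves finitely many of them.

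From any subsequence we can extract another along which, for each $k$, the tuple $P_k^N$ is eventually equal to some $P_k$. Theorem \ref{known} gives $\norm{P_k(w)-P_l(w)}\leq1/k+1/l$. So $P_k(w)$ converges in norm to a tuple $z$ of elements of $C^*(w)$, and $\norm{z-P_k(w)}\leq1/k$. By (A) and Theorem \ref{known}, along this subsequence $F^N$ converges strongly to $z$ almost surely. This is the first claim.

Assume now that $F^N$ converges in distribution to $y$. Every such limit $z$ has the distribution of $y$. Hence $\norm{Q(z\otimes I_M,1\otimes Y^M)}=\norm{Q(y\otimes I_M,1\otimes Y^M)}$ for all $M$. Since the initial subsequence was arbitrary, we have along the whole sequence
$$\limsup_{N\to\infty}\Big|\norm{Q(P_k^N(w)\otimes I_M,1\otimes Y^M)}-\norm{Q(y\otimes I_M,1\otimes Y^M)}\Big|\leq\frac{C'}k ,$$
where $C'$ only depends on $Q$, $\norm y$ and $\sup_M\norm{Y^M}$.

By Theorem \ref{known}, we may replace $P_k^N(w)$ with $P_k^N(W^N)$ in the first norm. By (A), we may then replace $P_k^N(W^N)$ with $F^N$, at the price of increasing $C'$. Letting $k\to\infty$ proves \eqref{tens}. The same argument with $M=1$, applied to norms and to traces, gives the almost sure strong convergence.

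\subsection{Proof of Corollary \ref{outl}}

Let $\Delta$ be the distance from $x$ to the spectrum of $f(X)$. It is a $K$-Lipschitz function. If $\P(\Delta\leq\varepsilon/2)<1/2$, then \eqref{conc} gives $\P(\Delta\leq\varepsilon/4)\leq e^{-N\varepsilon^2/32K^2}$, which is the second statement.

Otherwise, fix a smooth function $0\leq\phi\leq1$, equal to $1$ on $[-1/2,1/2]$ and supported in $[-1,1]$. Let $g=\phi((f-x)/\varepsilon)$. Fourier inversion shows that $\norm{\phi(A)-\phi(B)}\leq C\norm{A-B}$ for Hermitian $A,B$. So $g$ is equivariant and $(CK/\varepsilon)$-Lipschitz. We have $\opn g\geq2^{-1/2}$ and $\trn g\leq1$. Equation \eqref{GN} then forces
$$\trn g\geq c\,(\varepsilon/K)^9 .$$
The expected number of eigenvalues in $[x-\varepsilon,x+\varepsilon]$ is at least $N\trn g^2$, which gives the first statement.

For the last claim, we may subtract a scalar and assume that $\E[\tr f^N(W^N)]=0$. By Theorem \ref{main}, almost surely for $N$ large, $f^N(W^N)$ is within $\varepsilon$ of $P(W^N)$ for some $P$ in a finite set. Replacing $P$ with $(P+P^*)/2$, we may assume that it is self-adjoint. By strong convergence, the spectrum of $P(W^N)$ converges for the Hausdorff distance to that of $P(w)$, which is an interval. Hence all the gaps of $f^N(W^N)$ are eventually smaller than $3\varepsilon$.

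\subsection{Proof of Corollary \ref{sde}}

On $[0,t]$ we use the L\'evy--Ciesielski expansion $B^N_{t'}=\sum_{j\geq1}\lambda_j(t')W_j^N$, where the $W_j^N$ are independent GUE $d$-tuples. The first $2^k$ terms give the linear interpolation of $B^N$ on a grid of mesh $t2^{-k}$. Consequently
$$\sum_{j\geq1}\lambda_j(t')^2\leq t,\qquad\sum_{j>2^k}\lambda_j(t')^2\leq t2^{-k}.$$
By Gr\"onwall's lemma, adding a path $\gamma$ to $B^N$ changes $Z_t^N$ by at most $e^{Lt}\sup_{t'\leq t}|\gamma_{t'}|$. So $Z_t^N$ is an equivariant function of the $W_j^N$ which is $e^{Lt}\sqrt t$-Lipschitz. As a function of $(W_j^N)_{j>2^k}$ alone, it is $e^{Lt}\sqrt{t2^{-k}}$-Lipschitz. Let
$$f_k^N=\E\big[Z_t^N\ \big|\ W_1^N,\dots,W^N_{2^k}\big].$$
Applying \eqref{net} conditionally to each of the $d$ matrices, we get
$$\P\Big(\norm{Z_t^N-f_k^N}\geq Ce^{Lt}\sqrt{t2^{-k}}\Big)\leq d\,e^{-N}.$$
Each component of $f_k^N$ is an equivariant $e^{Lt}\sqrt t$-Lipschitz function of $2^kd$ GUE matrices. Its mean trace is bounded uniformly in $N$, because Gr\"onwall's lemma also gives $\E|Z_t^N|\leq C_{L,t,d}\sqrt N$. Theorem \ref{main} therefore applies to $f_k^N$. As $k$ is arbitrary, $Z_t^N$ has property (A), and we conclude as in the proof of Corollary \ref{strong}.

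\begin{thebibliography}{99}

\bibitem{BBH} A. S. Bandeira, M. T. Boedihardjo and R. van Handel, Matrix concentration inequalities and free probability, \emph{Invent. Math.} 234 (2023).

\bibitem{Bia} P. Biane, Free hypercontractivity, \emph{Comm. Math. Phys.} 184 (1997).

\bibitem{BD} E. Blanchard and K. Dykema, Embeddings of reduced free products of operator algebras, \emph{Pacific J. Math.} 199 (2001).

\bibitem{BC} C. Bordenave and B. Collins, Norm of matrix-valued polynomials in random unitaries and permutations, arXiv:2304.05714.

\bibitem{Boz} M. Bo\.zejko, Ultracontractivity and strong Sobolev inequality for $q$-Ornstein--Uhlenbeck semigroup $(-1<q<1)$, \emph{Infin. Dimens. Anal. Quantum Probab. Relat. Top.} 2 (1999).

\bibitem{Caf} L. A. Caffarelli, Monotonicity properties of optimal transportation and the FKG and related inequalities, \emph{Comm. Math. Phys.} 214 (2000).

\bibitem{CGH} C.-F. Chen, J. Garza-Vargas and R. van Handel, A new approach to strong convergence II. The classical ensembles, arXiv:2412.00593.

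\bibitem{Cho} M. Choda, Reduced free products of completely positive maps and entropy for free product of automorphisms, \emph{Publ. Res. Inst. Math. Sci.} 32 (1996).

\bibitem{CM} B. Collins and C. Male, The strong asymptotic freeness of Haar and deterministic matrices, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 47 (2014).

\bibitem{Dal} S. Dallaporta, Eigenvalue variance bounds for Wigner and covariance random matrices, \emph{Random Matrices Theory Appl.} 1 (2012).

\bibitem{EI} A. Eskenazis and P. Ivanisvili, Dimension independent Bernstein--Markov inequalities in Gauss space, \emph{J. Approx. Theory} 253 (2020).

\bibitem{GS} A. Guionnet and D. Shlyakhtenko, Free diffusions and matrix models with strictly convex interaction, \emph{Geom. Funct. Anal.} 18 (2009).

\bibitem{Haa} U. Haagerup, An example of a non nuclear $C^*$-algebra, which has the metric approximation property, \emph{Invent. Math.} 50 (1979).

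\bibitem{HT} U. Haagerup and S. Thorbj\o rnsen, A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group, \emph{Ann. of Math.} 162 (2005).

\bibitem{Hay} B. Hayes, A random matrix approach to the Peterson--Thom conjecture, \emph{Indiana Univ. Math. J.} 71 (2022).

\bibitem{Jek} D. Jekel, An elementary approach to free entropy theory for convex potentials, \emph{Anal. PDE} 13 (2020).

\bibitem{JLS} D. Jekel, W. Li and D. Shlyakhtenko, Tracial smooth functions of non-commuting variables and the free Wasserstein manifold, \emph{Dissertationes Math.} 580 (2022).

\bibitem{JNP} D. Jekel, E. A. Nikitopoulos and F. Parraud, Asymptotic expansion for transport maps between laws of multimatrix models, arXiv:2604.03213.

\bibitem{Mec} E. S. Meckes, \emph{The Random Matrix Theory of the Classical Compact Groups}, Cambridge University Press, 2019.

\bibitem{MM} E. S. Meckes and M. W. Meckes, Spectral measures of powers of random matrices, \emph{Electron. Commun. Probab.} 18 (2013).

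\bibitem{MN} M. Mendel and A. Naor, Nonlinear spectral calculus and super-expanders, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 119 (2014).

\bibitem{Par} F. Parraud, Asymptotic expansion of smooth functions in deterministic and iid Haar unitary matrices, and application to tensor products of matrices, arXiv preprint, 2023.

\bibitem{PV} M. Pimsner and D. Voiculescu, $K$-groups of reduced crossed products by free groups, \emph{J. Operator Theory} 8 (1982).

\bibitem{Pro} C. Procesi, The invariant theory of $n\times n$ matrices, \emph{Adv. Math.} 19 (1976).

\bibitem{Shl97} D. Shlyakhtenko, Limit distributions of matrices with bosonic and fermionic entries, in \emph{Free Probability Theory}, Fields Inst. Commun. 12, 1997.

\bibitem{Shl26} D. Shlyakhtenko, Failure of strong convergence of matrices with fermionic entries, arXiv:2606.28648.

\bibitem{Voi} D. Voiculescu, Limit laws for random matrices and free products, \emph{Invent. Math.} 104 (1991).

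\bibitem{Wei} F. B. Weissler, Two-point inequalities, the Hermite semigroup, and the Gauss--Weierstrass semigroup, \emph{J. Funct. Anal.} 32 (1979).

\end{thebibliography}

\end{document}
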